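\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{assumptions}[proposition]{Assumptions}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\diverg}{div}
\title{On the branching set of the multiple membrane problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

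\begin{document}
\maketitle

\begin{abstract}
We study minimizers of the Dirichlet energy with a nondegenerate analytic force among maps with values in a convex polyhedron. The main example is the $N$-membrane problem. For every $N$ and in every dimension $d$, we prove that the free boundary is an analytic hypersurface outside a closed set of Hausdorff dimension at most $d-2$, which is optimal. In particular, away from such a set, free boundaries that meet coincide locally. The main tool is a three-ball inequality for the distance from the family of exact analytic solutions, obtained through complex dilations and a positivity property of the Newtonian kernel on analytic hypersurfaces.
\end{abstract}
\noindent{\footnotesize\textbf{AMS-Subject Classification}. 35R35, 35B60, 35J88.}

\tableofcontents

\section{Introduction}
Let $\Omega$ be an open set in $\R^d$, $d\ge2$, let $\cP\subset\R^N$ be a closed convex polyhedron with nonempty interior, and let $f:\Omega\to\R^N$. We are interested in the local minimizers of
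\begin{equation}\label{e:J}
J(u)=\int\tfrac12|\nabla u|^2+f\cdot u\qquad\text{among maps }u\in H^1_{loc}(\Omega;\cP).
\end{equation}
For $\cP=[0,\infty)$ this is the classical obstacle problem. The choice
\[
\cP=\{u_1\ge\dots\ge u_N\},\qquad f_1>\dots>f_N,
\]
gives the \emph{$N$-membrane problem}, which has $N-1$ interacting free boundaries $\Gamma_i=\Omega\cap\partial\{u_i>u_{i+1}\}$. Its solutions are $C^{1,\alpha}$ by \cite{CV} and $C^{1,1}$ by \cite{SY1}, and the sets $\Gamma_i$ are Lebesgue negligible \cite{LR}. Savin and Yu proved that the $\Gamma_i$ are of class $C^{1,\log}$ near the so-called regular intersections, when $N=3$ \cite{SY2} and when $d=2$ \cite{SY3}. These results leave open the size of the set where two free boundaries meet without coinciding.

For a face $F$ of $\cP$ (including $\cP$ itself), let $\ri F$ be its relative interior, $T_F$ its direction space, and $\pi_F$ the orthogonal projection on $T_F$. We assume the nondegeneracy condition
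\begin{equation}\label{e:H}
\pi_Ff(X)\ne\pi_{F'}f(X)\qquad\text{for all }X\in\Omega\text{ and all faces }F'\subsetneq F,
\end{equation}
which for the obstacle problem reads $f\neq0$. The \emph{phase} at $X$ is the face $F(X)$ such that $u(X)\in\ri F(X)$. The \emph{free boundary} $\Gamma(u)$ is the set where the phase is not locally constant. We call $X\in\Gamma(u)$ \emph{regular} if, near $X$, the set $\Gamma(u)$ is an analytic hypersurface, the phase is constant on it and on each of its sides, and $u$ is analytic up to it from each side. The \emph{branching set} is the relatively closed set
\[
\cB(u):=\{X\in\Gamma(u)\ :\ X\text{ is not regular}\}.
\]
A branching point can have the same blow-up as a regular point, so the stratification by blow-ups does not bound $\cB(u)$.

The prototype of this difficulty is the branch set of an area-minimizing current, which has codimension two by Almgren's theorem \cite{Alm,DS}. Ferreri, Spolaor and Velichkov \cite{FSV} obtained the same bound for a one-phase Bernoulli free boundary touching an analytic wall, by comparing the solution with the Cauchy--Kovalevskaya solution attached to the wall. For the two-phase Bernoulli problem see \cite{FSV2,TP}. At an interior branching point no analytic hypersurface is given, and producing one is the main issue. For the obstacle problem this was done in the plane by Sakai \cite{Sak}, with complex analysis. In higher dimension Franceschini and Zato\'n \cite{FZ}, following \cite{Caf,FS}, showed that outside a set of dimension $d-2$ the solution has an expansion of every order at singular points. The optimal dimension of the branching set is recorded as open in \cite{FSV}.

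In this paper we treat an arbitrary number of free boundaries collapsing on each other. Our main result is the following.

\begin{theorem}[Dimension of the branching set]\label{t:main}
Let $f$ be real analytic and satisfy \eqref{e:H}, and let $u$ be a local minimizer of \eqref{e:J}. Then
\[
\dim_{\mathcal H}\cB(u)\le d-2 .
\]
\end{theorem}

\begin{remark}
The bound is attained by $u=x_1^2+x_2^2$, with $\cP=[0,\infty)$. It fails for $C^\infty$ forces: for $\cP=[0,\infty)^2$ take $u_i=(x_d-\phi_i)_+^2$, where $\phi_1,\phi_2$ are small smooth functions of $x_1,\dots,x_{d-1}$ that agree exactly on a nowhere dense set of positive measure. We do not prove that $\mathcal H^{d-2}(\cB(u))$ is locally finite.
\end{remark}

Two further statements come out of the analysis:
\begin{enumerate}
\item a structure theorem for the $N$-membrane problem (Corollary \ref{c:membranes});
\item a strong unique continuation theorem for free boundaries (Theorem \ref{t:ucp}).
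\end{enumerate}

\subsection{Main ideas and sketch of the proof}
\noindent\textbf{Step 1. Exact solutions in place of a center manifold.} In each ball we measure the distance of $u$ from \emph{all} the Cauchy--Kovalevskaya solutions attached to almost flat analytic hypersurfaces. This combines the comparison in \cite{FSV} with the idea, used for varifolds in \cite{BDF}, of an excess relative to exact solutions. The linearized problem is a thin obstacle system, and the error of linearization is superlinear.

\medskip\noindent\textbf{Step 2. A three-ball inequality.} The best approximation changes with the scale, so we cannot use a frequency function. We follow instead the Taylor coefficients of suitable Cauchy data. There are two mechanisms of branching.
\begin{itemize}
\item \emph{Crossing free boundaries.} These appear for $N\ge3$ membranes and give perturbations without a sign. We extend the corresponding harmonic functions across the interface with an arbitrarily small loss of radius. The proof uses complex dilations, a device from spectral theory \cite{AC}.
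\item \emph{Thin contact sets.} These give a source with a sign. We show that the spherical means of its potential along the interface have positive even Taylor coefficients. The use of a sign to control all the coefficients comes from the local Hopf lemma of Baouendi and Rothschild \cite{BR}, and we estimate the coefficients by singularity analysis \cite{FO}.
\end{itemize}

\noindent\textbf{Step 3. Finite order.} The excess is comparable, up to powers, with the thickness of the transition layer. Propagation of smallness shows that its logarithm is doubling. By Step 2, this is incompatible with decay of infinite order, unless the excess vanishes.

\medskip\noindent\textbf{Step 4. Blow-up.} At each scale, either the excess decays fast, or the branching points lie near a set of dimension $d-2$. A weighted covering concludes the proof. Uniqueness of blow-ups is not needed.

\subsection{The $N$-membrane problem}
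\begin{corollary}[Structure of the free boundaries]\label{c:membranes}
Let $u$ solve the $N$-membrane problem with analytic forces $f_1>\dots>f_N$. There is a relatively closed set $\cB$, with $\dim_{\mathcal H}\cB\le d-2$, such that near every point of $\bigcup_i\Gamma_i\setminus\cB$ each $\Gamma_i$ is either empty or equal to one and the same analytic hypersurface. The membranes are analytic up to it from both sides.
\end{corollary}
\begin{proof}
Faces correspond to partitions of $\{1,\dots,N\}$ into consecutive blocks, and $\pi_F$ averages over each block. The averages of $f$ on adjacent blocks differ, so \eqref{e:H} holds. Finally, $\Gamma(u)=\bigcup_i\Gamma_i$.
\end{proof}
A weighted scalar product on $\R^N$ covers membranes with different tensions.

\subsection{Unique continuation for free boundaries}
\begin{theorem}[Contact of infinite order]\label{t:ucp}
Let $u$ be as in Theorem \ref{t:main} and let $X_0\in\Gamma(u)$. Suppose that $\mathcal S$ is a $C^1$ hypersurface through $X_0$ and that, for every $A$,
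\[
\sup_{\Gamma(u)\cap B_r(X_0)}\dist(\cdot,\mathcal S)+\sup_{\mathcal S\cap B_r(X_0)}\dist(u,F(X_0))=O(r^A)\qquad\text{as }r\to0.
\]
Then $X_0$ is regular.
\end{theorem}

\section{Reduction to a conical constraint and exact analytic solutions}
We write $X=(x,t)\in\R^{d-1}\times\R$ and $u_{X,r}(Y)=r^{-2}u(X+rY)$. Working \emph{at unit scale} means replacing $u$ and $f$ by $u_{X,r}$ and $f(X+r\,\cdot)$. Balls in the hyperplane $\{t=0\}$ carry a prime.

\subsection{Basic properties}
In a ball, let $u_\eps$ minimize $J+\frac1{2\eps}\int\dist^2(\cdot,\cP)$ with the boundary values of $u$. The function $q=\dist(u_\eps,\cP)$ satisfies $\Delta q\ge q/\eps-|f|$ where it is positive, so $q\le\eps\sup|f|$. Letting $\eps\to0$ gives $\Delta u\in L^\infty_{loc}$. The multiplier $\mu:=f-\Delta u$ satisfies $\mu\cdot(e-u)\ge0$ for every $e\in\cP$. Almost everywhere on $\{u\in\ri F\}$ the derivatives of $u$ lie in $T_F$, while $\mu\perp T_F$. Hence
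\begin{equation}\label{e:EL}
\Delta u=\pi_{F(X)}f\qquad\text{and}\qquad\mu\cdot\partial_iu=0\qquad\text{a.e.}
\end{equation}
Near a point $X_0$ with phase $F_*$, the map $\pi_{F_*}u$ is analytic, and $\pi_{F_*}^\perp(u-u(X_0))$ solves a problem of the same kind with values in a pointed cone. Adding a dummy variable replaces $\cB(u)$ by $\cB(u)\times\R$. Thus it suffices to estimate $\cB(u)\cap\{u=0\}$ under the following

\begin{assumptions}[Conical constraint]
We have $d\ge3$, and $\cP$ is a pointed polyhedral cone. We fix $\xi\in\R^N$ with $\xi\cdot e\ge|e|$ on $\cP$. All balls lie in a sufficiently small neighborhood of a point $X_0$.
\end{assumptions}

Now $\mu\cdot u=0$, and $\mu\cdot e\ge0$ on $\cP$. The constants $c,C$ depend on $d,\cP,f$ and a bound for $u$. The constants $K$ may also depend on a parameter $\theta\in(0,1)$. The Harnack inequality for $\xi\cdot u$ and the gradient estimate give
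\begin{equation}\label{e:growth}
\sup_{B_r(X)}|u|\le C(|u(X)|+r^2),\qquad|\nabla u|^2\le C|u|.
\end{equation}
We will use the classical consequence of the maximum principle \cite{Caf}:
\begin{equation}\label{e:ND}
q\ge0,\quad\Delta q\ge c\text{ in }\{q>0\},\quad q(Y)>0\qquad\Longrightarrow\qquad\sup_{B_s(Y)}q\ge cs^2/2d .
\end{equation}
We will also use Hoffman's bound \cite{Hof}: for a linear map $A$, we have $\dist(e,\cP\cap\ker A)\le C|Ae|$ on $\cP$.

A face $F$ is \emph{admissible} if $\pi_Ff\in\ri F$ and $\pi_F^\perp f\cdot e\ge0$ on $\cP$. In this case the face $F'=\cP\cap(\pi_F^\perp f)^\perp$ satisfies $\pi_{F'}f=\pi_Ff$, so $F'=F$ by \eqref{e:H}. Therefore
\begin{equation}\label{e:strict}
\pi_F^\perp f\cdot e\ge c\dist(e,F)\qquad\text{for all }e\in\cP .
\end{equation}
Admissibility is an open condition on $X$ by \eqref{e:strict} and a closed one by \eqref{e:H}, so it does not depend on $X$.

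Let $F_+\ne\{0\}$ and $F_-$ be admissible, and set $F_0=F_+\cap F_-$. We write $T_\pm,T_0$ and $\pi_\pm,\pi_0$ for the corresponding spaces and projections. A \emph{planar cone} at $X$, with unit normal $\nu$, is a map
\[
p(Y)=\tfrac12\pi_\pm f(X)\,(Y\cdot\nu)^2\qquad\text{for }\pm Y\cdot\nu\ge0.
\]
By \eqref{e:EL}, these are all the nonzero, one-dimensional, $2$-homogeneous solutions with force $f(X)$. The ball $B_r(X)$ is \emph{$\eps$-flat} (with respect to $p$) if $r\le\eps$ and $|u_{X,r}-p|\le\eps$ in $B_1$.

\begin{remark}[Non-degeneracy]\label{r:nonzero}
If $X_j\in\Gamma(u)$ and $r_j\to0$, then $u_{X_j,r_j}$ does not converge to zero in $B_1$. Otherwise the face $\{0\}$ is admissible, and $\Delta|u|\ge f\cdot u/|u|\ge c$ on $\{u\ne0\}$ by \eqref{e:strict}. Then \eqref{e:ND} forces $u\equiv0$ near $X_j$.
\end{remark}

\subsection{Extension of harmonic functions}
The \emph{Lie ball} $\cL_r\subset\C^d$ is the convex hull of $\{\zeta X:\zeta\in\C,\ |\zeta|\le1,\ X\in B_r\}$. It is the ball of the norm $x+iy\mapsto(|x|^2+|y|^2+2|x\wedge y|)^{1/2}$, and $\cL_r'=\cL_r\cap\C^{d-1}$ is the Lie ball of $\C^{d-1}$. We recall two facts \cite{Sic,Mor}. A homogeneous polynomial has the same supremum on $B_r$ and on $\cL_r$. A harmonic function in $B_1$ extends holomorphically to $\cL_1$, and $\sup_{\cL_\theta}|w|\le K\|w\|_{L^1(B_1)}$.

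In the next two propositions $\gamma$ is holomorphic in $\cL_1'$, real on $B_1'$, and $|\gamma|\le\eps$, where $\eps=\eps(d,\theta)$ is small. We denote its real graph by $\Gamma$. The proofs are postponed to the appendix.

\begin{proposition}[Extension with almost no loss of radius]\label{p:ext}
Let $g,k$ be bounded holomorphic functions in $\cL_1'$.
\begin{itemize}
\item[(i)] If $w$ is harmonic in $B_1\cap\{t>\gamma\}$, continuous up to $\Gamma$, and $w(x,\gamma(x))=g(x)$, then $w$ extends harmonically to $B_\theta$, and $\sup_{B_\theta}|w|\le K(\|w\|_{L^1(B_1\cap\{t>\gamma\})}+\sup|g|)$.
\item[(ii)] There is a unique harmonic function $w$ in $B_\theta$ with $w=g$ and $\partial_tw=k$ on $\Gamma$. It satisfies $\sup_{B_\theta}|w|\le K(\sup|g|+\sup|k|)$.
\end{itemize}
\end{proposition}

For $a$ holomorphic near $0\in\C^{d-1}$, let $I_n(a)$ be the coefficient of $\rho^n$ in $\fint_{\mathbb S^{d-2}}a(\rho\omega)\,d\omega$. By Cauchy's inequality, $|I_n(a)|\le r^{-n}\sup_{\cL_r'}|a|$.

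\begin{proposition}[Positivity of the kernel]\label{p:pos}
For $y\in B_\theta'\setminus\{0\}$ and $z$ near $0$, let
\[
k_y(z)=\big((z-y)\cdot(z-y)+(\gamma(z)-\gamma(y))^2\big)^{(2-d)/2}.
\]
Then $I_n(k_y)\ge c\,n^{-1}|y|^{2-d-n}$ for every even $n\ge2$.
\end{proposition}

\subsection{Models and excess}
We fix $\eps_0>0$, small in terms of $\cP$ and $f(X_0)$, and we assume $|f-f(X_0)|\le\eps_0/10$.

\begin{definition}[Models]
A \emph{model} in $B_r(X)$ is a pair of maps $U^\pm:B_r(X)\to T_\pm$ such that, for some unit vector $\nu$,
\[
\Delta U^\pm=\pi_\pm f,\qquad|D^2U^\pm-\pi_\pm f(X_0)\,\nu\otimes\nu|\le\eps_0,
\]
the \emph{interface} $\Gamma_U=\{\xi\cdot\partial_\nu U^+=0\}$ meets $\overline B_{r/10}(X)$, and $U^\pm=\nabla U^\pm=0$ on $\Gamma_U$. We set $U=U^\pm$ on the side $\{\pm\xi\cdot\partial_\nu U^+\ge0\}$. The \emph{excess} $E$ is given by
\[
D(X,r)=\min_U\fint_{B_r(X)}|u-U|,\qquad E(X,r)=r^{-2}D(X,r),\qquad\bar E=\min\{E,1\},
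\]
where the minimum runs over all models, with all choices of $F_\pm$ and $\nu$.
\end{definition}

The interface is an analytic graph of slope $O(\eps_0)$. Integrating from it along $\nu$, we see that $U^\pm\in\ri F_\pm$ in $B_{3r/4}(X)\setminus\Gamma_U$. Thus $U$ is there a solution, with multiplier $\mu_U=\pi_\pm^\perp f$. The class of models is compact, so \emph{optimal} models exist. In particular, $X\in\Gamma(u)$ is regular if $E(X,r)=0$ for some $r$.

Let $Q$ be the Cauchy--Kovalevskaya solution of $\Delta Q=f$ with zero Cauchy data on a hyperplane through $X$. The \emph{plane model} $\pi_\pm Q$ differs from a planar cone by $O(r)$ at unit scale. Hence $E\le C\eps$ in an $\eps$-flat ball. We will use two observations, at unit scale and with $r\to0$.
\begin{itemize}
\item[(M1)] Suppose that models converge in $L^1(B_1)$ to a planar cone with normal $e_d$. By compactness and analyticity, up to exchanging the signs, they have the same faces as the cone, and the harmonic maps $U^\pm-\pi_\pm Q$ tend to zero locally uniformly in $\cL_1$. By the implicit function theorem, for each $\theta<1$ the interfaces are eventually graphs of functions that are holomorphic in $\cL_\theta'$ and tend to zero there.
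\item[(M2)] Conversely, each $\gamma$ as in Proposition \ref{p:ext}, with $\eps$ small, is the interface of a model in $B_\theta$. It suffices to correct the Cauchy data of $Q$ on $\Gamma$ by Proposition \ref{p:ext}(ii).
\end{itemize}

\section{Linearization estimates}
From now on $\alpha=1/(d+2)$.

\begin{lemma}[Transition layer]\label{l:layer}
At unit scale, let $U$ be a model in $B_1$, $v=u-U$, $\varrho=\dist(\cdot,\Gamma_U)$ and $\fint_{B_1}|v|\le\delta\le1/K$. Let $\theta=1/2$, or let $\theta<1$ be arbitrary and $U$ sufficiently close to a planar cone. Then, in $B_\theta$:
\begin{itemize}
\item[(i)] $|v|\le K\delta$, $|\nabla v|\le K\delta^{1/2}$, and $\int(|\nabla v|^2+|\pi_\pm^\perp u|)\le K\delta^2$ on the side $\pm$;
\item[(ii)] $u\in\ri F_\pm$ at all points of the side $\pm$ with $\varrho\ge\delta^\alpha$;
\item[(iii)] $\int\varrho\,|\Delta v|+\int_{\Gamma_U}\dist(u,F_0)\le K\delta^{1+\alpha}$.
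\end{itemize}
\end{lemma}
\begin{proof}
We work in slightly larger balls, where $U$ is still a solution. By \eqref{e:strict},
\begin{equation}\label{e:sub}
v\cdot\Delta v=\mu_U\cdot u+\mu\cdot U\ge c|\pi_\pm^\perp u|.
\end{equation}
Thus $|v|$ is subharmonic. Claim (i) follows from Caccioppoli's inequality and from $|\Delta v|\le C$.

Let $\mathcal Z$ be the set of points of the side $\pm$ where $u\notin\ri F_\pm$. For $Y\in\mathcal Z$ let $B=B_{\lambda\varrho(Y)}(Y)$, with $\lambda=\lambda(\theta)$ small. We claim that
\begin{equation}\label{e:bad}
\int_B|\nabla v|^2+|\pi_\pm^\perp u|\ge\varrho(Y)^{d+2}/K.
\end{equation}
If this fails with $K$ large, then $|\nabla v|\ll\varrho$ in $\frac12B$, because $|\Delta v|\le C$. Let $\xi_i\cdot e\ge0$ be a defining inequality of $\cP$ that is not an identity on $F_\pm$. Then $|\partial_\nu(\xi_i\cdot U)|\ge c\varrho$. So the nonnegative function $\xi_i\cdot u$ has no critical points in $\frac12B$, and is positive there. It follows that $\mu\perp T_\pm$ in $\frac12B$. For $q=\pi_\pm^\perp u$ we get $\mu\cdot q=0$ and $q\cdot\Delta q=\pi_\pm^\perp f\cdot u\ge c|q|$, while $q(Y)\neq0$. Now \eqref{e:ND} and the subharmonicity of $|q|$ give \eqref{e:bad}.

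From \eqref{e:bad} and (i) we get $\varrho\le K\delta^{2\alpha}$ on $\mathcal Z$, which proves (ii). By Vitali's covering lemma we also get $\int_{\mathcal Z}\varrho^2\le K\delta^2$. Let $h=\delta^{2/3}$. Since $\Delta v=0$ a.e.\ outside $\mathcal Z$, we have $\int\varrho|\Delta v|\le K(h^2+\delta^2/h)$. Averaging over a layer of height $h$ and using (i), we find
\[
\int_{\Gamma_U}|\pi_\pm^\perp u|\le K(\delta^2/h+h^{1/2}\delta).
\]
Both bounds are $K\delta^{4/3}$. Hoffman's bound $\dist(u,F_0)\le C(|\pi_+^\perp u|+|\pi_-^\perp u|)$ concludes the proof.
\end{proof}

Let $\delta_0$ be a small constant. We say that $X'\in B_{r/4}(X)$ is \emph{central} for $B_r(X)$ if $E(X,r)\le\delta_0$ and $\dist(X',\Gamma_U)\le rE(X,r)^\alpha$ for an optimal model $U$. If $E(X,r)\le\delta_0$, all the points of $\Gamma(u)\cap B_{r/4}(X)$ are central by Lemma \ref{l:layer}(ii).

\begin{lemma}[Change of scale]\label{l:scale}\
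\begin{itemize}
\item[(i)] If $X'$ is central for $B_r(X)$ and $E(X,r)\le\delta\le\delta_0$, there is a planar cone with respect to which $B_{\lambda r}(X')$ is $C(\lambda+\lambda^{-2}\delta^\alpha)$-flat for all $\lambda\le1/4$.
\item[(ii)] If $X'\in\Gamma(u)\cap B_{r/4}(X)$ and $\lambda\le1/4$, then $\bar E(X',\lambda r)\le C\lambda^{-d-2}\bar E(X,r)$.
\item[(iii)] For every $\eps>0$ there are $A\ge4$ and $\eta>0$ with the following property. If $X$ is central for $B_r(X)$ and $E(X,r)\le\eta r/R$ for all $r\in[\rho,R]$, then the balls $B_r(X)$ with $r\in[\rho/A,R/A]$ are $\eps$-flat with respect to a single planar cone.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), expand $U^\pm$ to second order at the point of $\Gamma_U$ closest to $X'$, and use Lemma \ref{l:layer}(i). For (ii), the optimal model restricts to a model in $B_{\lambda r}(X')$ if $E\le\delta_0$ and $\lambda\ge10E^\alpha$; otherwise the right-hand side exceeds $1$. For (iii), let $p_r$ be the cone given by (i) with $\delta=\eta r/R$. Comparing at radius $\delta^{\alpha/4}r$, we get $|p_r-p_{r/2}|\le C\delta^{\alpha/4}$ in $B_1$. So the cones at the dyadic radii lie within $C\eta^{\alpha/4}$ of $p_R$. We conclude by (i) with $\lambda\in[\frac1{2A},\frac1A]$, choosing first $A$ and then $\eta$.
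\end{proof}

\begin{lemma}[Comparison of two models]\label{l:two}
Let $U,\tilde U$ be models in $B_1$, sufficiently close (depending on $\theta$) to a planar cone with normal $e_d$, and let $\gamma,\tilde\gamma$ be their interfaces. If $\int_{B_1}|U-\tilde U|\le\delta$, then $|U^\pm-\tilde U^\pm|\le K\delta$ in $\cL_\theta$ and $|\gamma-\tilde\gamma|\le K\delta$ in $\cL_\theta'$.
\end{lemma}
\begin{proof}
By \eqref{e:sub}, $|U-\tilde U|\le K\delta$ on compact subsets. The maps $w^\pm=\tilde U^\pm-U^\pm$ are harmonic; let $m(s)=\max_\pm\sup_{B_s}|w^\pm|$. In any smaller Lie ball we have $|\gamma-\tilde\gamma|\le Km(s)$, and hence $|w^\pm(z,\gamma(z))|\le Km(s)^2$. The bound $|w^\pm|\le Km(s)^2$ also holds between the two real interfaces. By Proposition \ref{p:ext}(i), for each fixed $\theta_1<1$,
\[
m(\theta_1s)\le K(\theta,\theta_1)\big(\delta+m(s)^2\big)\qquad\text{for }\theta\le s\le\theta^{1/4}.
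\]
Each $w^\pm$ is bounded in $B_1$ and is $O(\delta)$ in a fixed ball. Propagation of smallness gives $m(\theta^{1/4})\le K\delta^b$, with $b=b(\theta)\in(0,1)$. We iterate the inequality above $\lceil\log_2(1/b)\rceil$ times, with $\theta_1$ close to $1$, and get $m(\theta^{1/2})\le K\delta$.
\end{proof}

\section{A three-ball inequality for the excess}
In this section we prove the following estimate. It is essential that $\vartheta$ can be arbitrarily small.

\begin{theorem}[Three-ball inequality]\label{t:three}
For every $\vartheta\in(0,1)$ there are $\eps,K>0$ with the following property. Suppose that, for all $r\in[\rho,R]$, the balls $B_r(X)$ are $\eps$-flat with respect to a single planar cone and $E(X,r)\le\eta r/R$. If $n\ge2$ is even and $Ke^{\vartheta n}\eta^\alpha\le1$, then
\[
D(X,s)\le Ke^{\vartheta n}\Big[\Big(\frac sR\Big)^nD(X,R)+\Big(\frac s\rho\Big)^nD(X,\rho)\Big]\qquad\text{for all }s\in[\rho,R].
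\]
\end{theorem}

We take $X=0$, normal $e_d$, and $\theta=e^{-\vartheta/15}$. Fix $e\in\ri F_0$ and set $\sigma=\pi_0\mu$. Since $\sigma\cdot e'\ge0$ for all $e'\in F_0$, we have
\[
|\sigma|\le C\,e\cdot\sigma .
\]

\subsection{The regular part of the solution}
We work at unit scale in a flat ball. Let $U$ be an optimal model, $\gamma$ its interface, $v=u-U$ and $\delta=D(0,1)$. Let $S$ be the Newtonian potential with $-\Delta S=\sigma\mathbf 1_{B_\theta}$.

\begin{lemma}[Regular part]\label{l:H}
We have $\int_{B_\theta}|\sigma|\le K\delta$. There are maps $H^\pm:B_{\theta^2}\to T_\pm$ with $\Delta H^\pm=\pi_\pm f$ such that
\begin{gather*}
\pi_0H^\pm=\pi_0u-S,\qquad\pi_0^\perp H^\pm=0\text{ on }\Gamma_U,\qquad|H^\pm-U^\pm|\le K\delta\text{ in }\cL_{\theta^2},\\
\int_{B_{\theta^2}\cap\{\pm(t-\gamma)>0\}}|u-H^\pm-S|\le K\delta^{1+\alpha}.
\end{gather*}
\end{lemma}
\begin{proof}
Uniqueness for the Cauchy problem gives $\pi_0U^+=\pi_0U^-$, so $-\Delta\pi_0v=\sigma$. Testing with $e$ times a cutoff bounds $\int|\sigma|$. Hence $\pi_0v-S$ is harmonic in $B_\theta$, with $L^1$ norm at most $K\delta$.

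Let $w=(\pi_+-\pi_0)v$. Choose a uniformly smooth domain $G$ that lies between the plus sides of $B_{\theta^{4/3}}$ and of $B_\theta$. Let $\phi^+$ be harmonic in $G$, equal to $0$ on $\partial G\cap\Gamma_U$ and to $w$ on the rest of $\partial G$. On $\Gamma_U$ we have $|w|\le\dist(u,F_0)$. Green's representation and Lemma \ref{l:layer}(iii) give
\[
\int_G|w-\phi^+|\le K\int_{\Gamma_U\cap B_\theta}|w|+K\int_G\varrho|\Delta w|\le K\delta^{1+\alpha}.
\]
By Proposition \ref{p:ext}(i), $\phi^+$ extends to $B_{\theta^{5/3}}$, where it is bounded by $K\delta$. We define $\phi^-$ in the same way and set $H^\pm=\pi_0u-S+\pi_0^\perp U^\pm+\phi^\pm$. The remaining component $\pi_\pm^\perp u$ is controlled by Lemma \ref{l:layer}(i).
\end{proof}

Define $\hat\gamma$ in $\cL'_{\theta^3}$ by the equation $\xi\cdot\partial_tH^+(z,\hat\gamma(z))=0$, and consider the Cauchy data
\[
a^\pm(z)=H^\pm(z,\hat\gamma(z)),\qquad b^\pm(z)=\partial_tH^\pm(z,\hat\gamma(z)).
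\]
They depend on $H^\pm$ in a Lipschitz way and vanish if $H^\pm=U^\pm$. Since $|\hat\gamma-\gamma|\le K\delta$,
\begin{equation}\label{e:ab}
|a|+|b|\le K\delta,\qquad a^\pm(z)=H^\pm(z,\gamma(z))+O(K\delta^2).
\end{equation}
A tilde denotes the same objects constructed in $B_\theta$ instead of $B_1$.

\begin{lemma}[One step]\label{l:step}
Let $m=\int_{B_\theta\setminus B_{\theta^2}}e\cdot\sigma$. Then, for every even $n\ge2$,
\begin{align}
&|\tilde a-a|+|\tilde b-b|\le K(m+\delta^{1+\alpha})\quad\text{in }\cL'_{\theta^5},\label{e:B}\\
&I_n(e\cdot\tilde a^+)-I_n(e\cdot a^+)\ge cm/n-K\theta^{-5n}\delta^{1+\alpha},\label{e:C}\\
&D(0,\theta^7)\le K\Big(\sup_{\cL'_{\theta^6}}(|a|+|b|)+\int_{B_\theta}|\sigma|+\delta^{1+\alpha}\Big).\label{e:D}
\end{align}
\end{lemma}
\begin{proof}
Restricting $U$ gives $D(0,\theta)\le C\delta$. By Lemma \ref{l:two}, $\tilde U^\pm-U^\pm$ and $\tilde\gamma-\gamma$ are $O(K\delta)$ in the Lie balls of radius $\theta^2$.

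Consider the harmonic map $\pi_0^\perp(\tilde H^\pm-H^\pm)$. Its $L^1$ norm on the side $\pm$ of $\Gamma_U$ is at most $K\delta^{1+\alpha}$, by Lemma \ref{l:H} and because the region between the interfaces has volume $O(K\delta)$. On the complex graph of $\gamma$ it is $O(K\delta^2)$, since $\pi_0^\perp\tilde H^\pm$ vanishes on the graph of $\tilde\gamma$ and $\partial_t\tilde H^\pm=O(K\delta)$ between the two graphs. Proposition \ref{p:ext}(i) now gives
\[
\tilde H^\pm-H^\pm=S-\tilde S+O(K\delta^{1+\alpha})\qquad\text{in }\cL_{\theta^4}.
\]
Here $S-\tilde S$ is the potential of $\sigma\mathbf 1_{B_\theta\setminus B_{\theta^2}}$, so it is bounded by $Km$ in $\cL_{\theta^3}$. This proves \eqref{e:B}.

By Lemma \ref{l:layer}(ii), $\sigma$ is supported within distance $\delta^\alpha$ of $\Gamma_U$. Moving it vertically onto $\Gamma_U$ changes $S-\tilde S$ by $O(K\delta^\alpha m)$ in $\cL_{\theta^3}$. Together with \eqref{e:ab}, this yields
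\[
e\cdot(\tilde a^+-a^+)(z)=c_d\int_{B_\theta\setminus B_{\theta^2}}k_y(z)\,e\cdot\sigma(y,t)\,dy\,dt+O(K\delta^{1+\alpha})\qquad\text{in }\cL'_{\theta^5},
\]
with $c_d>0$. Proposition \ref{p:pos}, rescaled to $\cL'_{\sqrt\theta}$, gives \eqref{e:C}.

Finally, let $\hat U$ be the model with interface $\hat\gamma$ given by (M2). The maps $H^\pm-\hat U^\pm$ are harmonic and have Cauchy data $(a^\pm,b^\pm)$. Between the interfaces of $U$ and $\hat U$ we have $|\hat U^\pm|\le K\delta^2$. So \eqref{e:D} follows from Proposition \ref{p:ext}(ii) and Lemma \ref{l:H}.
\end{proof}

\subsection{Summation over scales: proof of Theorem \ref{t:three}}
Let $r_j=\theta^jr_0$ for $0\le j\le J$, with $r_J=\rho$ and $r_0\in(\theta R,R]$. Let $a_j,b_j$ be the Cauchy data constructed in $B_{r_j}$, written in the original variables. Set
\[
D_j=D(0,r_j),\qquad\eps_j=D_jE(0,r_j)^\alpha,\qquad m_j=r_j^{2-d}\int_{B_{\theta r_j}\setminus B_{\theta r_{j+1}}}e\cdot\sigma,
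\]
\[
\mathcal M=r_0^{-n}D_0+r_J^{-n}D_J+\sum_{j\le J}r_j^{-n}\eps_j .
\]
The sum of the rescaled inequalities \eqref{e:C} telescopes. Estimating its two ends by \eqref{e:ab}, we get
\begin{equation}\label{e:mass}
\sum_{j<J}r_j^{-n}m_j\le Kn\theta^{-5n}\mathcal M=:\mathcal M'.
\end{equation}
Let $a_j^{(k)}$ be the homogeneous part of degree $k$ of $a_j$. If $k\ge n$, we write $a_j=a_0+\sum_{i<j}(a_{i+1}-a_i)$. By Cauchy's inequality, \eqref{e:ab} and \eqref{e:B},
\[
\sup_{\cL'_{\theta^6r_j}}|a_j^{(k)}|\le K\theta^k\Big[\Big(\frac{r_j}{r_0}\Big)^kD_0+\sum_{i<j}\Big(\frac{r_j}{r_i}\Big)^k(m_i+\eps_i)\Big]\le K\theta^kr_j^n\mathcal M'.
\]
If $k<n$, we write $a_j=a_J-\sum_{j\le i<J}(a_{i+1}-a_i)$ and reach the same final bound. The same argument applies to $r_jb_j$, with $k+1$ in place of $k$ in the powers of $r_j/r_i$. Summing in $k$, we obtain $|a_j|+r_j|b_j|\le Kr_j^n\mathcal M'$ in $\cL'_{\theta^6r_j}$. Moreover, by Lemma \ref{l:H} and \eqref{e:mass},
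\[
r_j^{2-d}\int_{B_{\theta r_j}}|\sigma|\le C\sum_{j\le i<J}m_i+KD_J\le Kr_j^n\mathcal M'.
\]
Thus \eqref{e:D} gives $D_{j+7}\le Kr_j^n\mathcal M'$, while $D_j\le CD_0$ for $j<7$ by restriction. Hence
\[
\max_jr_j^{-n}D_j\le K\theta^{-13n}\Big(r_0^{-n}D_0+r_J^{-n}D_J+\eta^\alpha\max_jr_j^{-n}D_j\Big).
\]
The hypothesis on $n$ allows us to absorb the last term. Passing from $r_j$ to $s$ and from $r_0$ to $R$, again by restriction, costs a factor $C\theta^{-2n}$.\qed

\section{Thickness of the transition layer and unique continuation}
The aim of this section is the following

\begin{theorem}[Finite order of the excess]\label{t:finite}
If $X\in\Gamma(u)$ and $E(X,r)=O(r^A)$ for every $A$, then $X$ is regular.
\end{theorem}

\subsection{Thickness and excess}
Fix faces $F_\pm$. In this subsection and the next, flatness refers to these faces and to the normal $e_d$. Set
\[
\Omega^\pm=\{u\in\ri F_\pm,\ \pm\partial_t(\xi\cdot u)>0\},
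\]
except that $\Omega^-=\{u=0\}$ when $F_-=\{0\}$. Let $Z$ be the complement of $\Omega^+\cup\Omega^-$, and let $\Sigma=Z\cup\partial\Omega^+$. The \emph{thickness} in a ball $B$ is
\[
\ell(B)=\sup_{Z\cap B}|u|+|Z\cap B|\qquad(\sup\emptyset=0).
\]
Unlike the excess, it is subadditive.

\begin{lemma}[Equivalence up to powers]\label{l:thick}
There are $\eps_1,c_0,\beta\in(0,1)$ such that, if $B_r(X)$ is $\eps_1$-flat, then:
\begin{itemize}
\item[(i)] $\ell(B_{r/2}(X))\le CE(X,r)^\alpha$, and the points of $\Sigma\cap B_{r/4}(X)$ are central;
\item[(ii)] $E(X,c_0r)\le C\big(r^{-d}\ell(B_r(X))\big)^\beta$.
\end{itemize}
\end{lemma}
\begin{proof}
We work at unit scale. By (M1) and Lemma \ref{l:layer}, the two sides of the layer $\{\varrho\le E^\alpha\}$ lie in $\Omega^+$ and $\Omega^-$. This gives (i).

For (ii), let $\ell>0$ be an upper bound for the thickness at unit scale; we may assume that it is small. Set $w=\xi\cdot u$, $\ell'=|\xi|\ell$ and $G^\pm=\{w>\ell'\}\cap\Omega^\pm$. These two sets partition $\{w>\ell'\}$ according to the sign of $\partial_tw$, so they are open. In $G^+$ we have $\Delta w=\varphi:=\xi\cdot\pi_+f\ge c$.

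By \eqref{e:growth} there is $b\in(0,1)$ with $b|\nabla w|^2\le\varphi w$ in $B_{3/4}$. Define $\psi$ by $\psi(\ell')=0$ and $\psi'(s)=1-(\ell'/s)^b$. Then $\overline w=\psi(w)\mathbf 1_{G^+}$ is $C^1$ and satisfies $\Delta\overline w\le\varphi$. The function $\underline w=(w-\ell')\mathbf 1_{G^+}$ satisfies $\Delta\underline w=\varphi$ where it is positive, and $0\le\underline w-\overline w\le C\ell^b$. Let $w^*\ge0$ solve the scalar obstacle problem $\Delta w^*=\varphi\mathbf 1_{\{w^*>0\}}$ in $B_{3/4}$, with boundary values $\underline w$. By comparison,
\[
\underline w\le w^*\le\overline w+C\ell^b .
\]
In particular, $w^*$ is close to a half-space solution. By the theorems of Caffarelli \cite{Caf} and Kinderlehrer--Nirenberg \cite{KN}, near the origin its free boundary is the graph of a function $\gamma$ that is holomorphic and bounded in a fixed ball $\cL_c'$, and $w^*$ is comparable to $(t-\gamma)_+^2$. After decreasing $c$, the function $\gamma$ is small there by normal families. From now on we work in $B_c$. With $h=C\ell^{b/2}$, we obtain
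\[
\{t>\gamma+h\}\subset G^+,\qquad w\le C\big((t-\gamma)_+^2+h^2\big)\text{ in }G^+.
\]
If $F_-=\{0\}$, it follows that $|u|\le Ch^2$ below the graph.

If $F_-\ne\{0\}$, the same construction in $G^-$ gives a graph $\gamma^-$, and $\gamma^-\le\gamma+2h$ because $G^+\cap G^-=\emptyset$. Suppose that $\{\gamma^-<t<\gamma\}$ contains a ball of radius $s$. In this ball $w\le Ch^2$, while $\Delta w\ge c$ outside $Z$. Testing with a cutoff gives $cs^d\le Ch^2s^{d-2}+C\ell$. Since the graphs are Lipschitz, $|\gamma-\gamma^-|\le C(h+\ell^{1/d})$.

Let $U$ be the model with interface $\gamma$, and let $h'=C(h+\ell^{1/d})$. On each side with $F_\pm\ne\{0\}$, the map $u-U^\pm$ is bounded and harmonic in $\{\pm(t-\gamma)>h'\}$. By \eqref{e:growth}, its Cauchy data on $\{t=\gamma\pm h'\}$ are $O(h')$. The Cauchy problem for bounded harmonic functions is H\"older stable away from the rest of the boundary \cite{ARRV}. Hence $\int_{B_{c_0}}|u-U|\le C\ell^\beta$.
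\end{proof}

\subsection{Doubling of the logarithm}
Suppose that Theorem \ref{t:finite} fails at $X=0$. By Lemma \ref{l:scale}(iii), $u_{0,r}$ converges to a planar cone, which determines the faces $F_\pm$ and the normal $e_d$. By Lemma \ref{l:thick}, the nonincreasing function
\[
L(r)=\log\big(1/\ell(B_r)\big)
\]
is \emph{finite}, and $L(r)/\log(1/r)\to\infty$ as $r\to0$.

\begin{proposition}[Doubling]\label{p:doubling}
We have $L(R/8)\le CL(R/2)$ for all small $R$.
\end{proposition}
\begin{proof}
Below, $o(1)$ refers to $R\to0$. Set $\tau_0=L(2R)/400$. We call $(a,w)$ a \emph{window} if $R/10\le a\le3R/2$, $0<w\le R/100$ and
\begin{equation}\label{e:window}
L(a+s)\ge\tau_0R/s\qquad\text{for all }s\in[w,R/2].
\end{equation}
Notice that $\log(1/s)=o(1)\,\tau_0R/s$, uniformly for $s\le R$. Let $c_1=c_0/100$.

\medskip\noindent\emph{Step 1. If $(a,w)$ is a window and $Y\in\Sigma\cap B_a$, the balls $B_s(Y)$ with $c_0c_1w\le s\le R/2$ are $o(1)$-flat.}
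Fix $\eps\ll c_0^2\eps_1$, and let $A$ be given by Lemma \ref{l:scale}(iii). Lemma \ref{l:layer}, applied to the plane model in $B_{4R}$, gives $Y\cdot e_d=o(R)$. So the claim holds for $s\ge c_0R/(4A)$. Suppose that $B_s(Y)$ is $3\eps$-flat for all $s\in[s_1,R/2]$, where $s_1\ge c_0c_1w$. By Lemma \ref{l:thick} and \eqref{e:window}, for these $s$ the point $Y$ is central for $B_{c_0s}(Y)$, and $E(Y,c_0s)\le o(1)s/R$. By Lemma \ref{l:scale}(iii), the balls with radii in $[c_0s_1/A,c_0R/(2A)]$ are $\eps$-flat with respect to one cone. Looking at the largest of them, we see that this cone is $2\eps$-close to the cone with normal $e_d$. So $3\eps$-flatness extends down to $s_1/2$, and we conclude by induction.

\medskip\noindent\emph{Step 2. There is $c_2\in(0,1)$ such that, for every $\Lambda\ge2$, for $R$ small depending on $\Lambda$, and for every window,}
\begin{equation}\label{e:prop}
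L(a')\ge c_2M,\qquad M:=\min\{L(a'-c_1w),\,\Lambda^2L(a+w)\},\qquad a'\in[a-2w,a].
\end{equation}
We have $M\ge L(a+w)\gg\log(1/w)$. Let $P\in Z\cap B_{a'}$. There is $Y\in\Sigma\cap B_{a'-2c_1w}$ with $|Y-P|\le4c_1w$. Indeed, if $Y=P$ does not work, we move $P$ horizontally towards the origin by $3c_1w$. Since $B_w(P)$ is $o(1)$-flat, the vertical line through the new point meets $\partial\Omega^+$ within distance $o(w)$.

By Lemma \ref{l:thick}(ii),
\[
E(Y,c_0c_1w)\le e^{-\beta M/2},\qquad E(Y,r)\le e^{-\beta L(a+w)/2}\le e^{-\beta M/(2\Lambda^2)}\quad\text{for }r\in[c_0c_1w,c_0w].
\]
We apply Theorem \ref{t:three} with the radii $c_0c_1w<10c_1w<c_0w$, and with the largest even $n\le\beta M/(4\log(10/c_0))$. Its hypotheses hold if $\vartheta$ is small in terms of $\Lambda$ and $R$ is small. We get
\[
E(Y,10c_1w)\le Ke^{\vartheta n}\big(10^{-n}+e^{-\beta M/4}\big)\le e^{-cM},
\]
with $c$ independent of $\Lambda$. By Lemma \ref{l:thick}(i), $\ell(B_{c_1w}(P))\le Ce^{-c\alpha M}$. Since $Cw^{-d}$ such balls cover $Z\cap B_{a'}$, we obtain \eqref{e:prop}.

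Iterating \eqref{e:prop} $\lceil2/c_1\rceil$ times gives $L(a)\ge c_3\min\{L(a-2w),\Lambda^2L(a+w)\}$, where $c_3\in(0,1)$ does not depend on $\Lambda$. We fix $\Lambda=2/c_3$. Then every window satisfies
\begin{equation}\label{e:slow}
L(a)\le\Lambda L(a+w)\qquad\Longrightarrow\qquad L(a-2w)\le\Lambda L(a).
\end{equation}

\noindent\emph{Step 3. Conclusion.} Call a window \emph{slow} if $L(a)\le\Lambda L(a+w)$. Let $w_j=2^{-j}R/100$ and $a_j=R+w_j$, so that $a_j+w_j=a_{j-1}$. Since $L(R)<\infty$, there is a first $j\ge1$ with $L(a_j)\le\Lambda L(a_{j-1})$. For $i<j$ we have $L(a_i)\ge2^iL(2R)$, which gives \eqref{e:window}. So $(a_j,w_j)$ is a slow window.

By \eqref{e:slow} and the monotonicity of $L$, if $(a,w)$ is a slow window, then so are $(a-2w,2w)$ and $(a-w,w)$, as long as they lie in the allowed range. We double the length until it equals $R/100$, which happens with $a\ge R-R/50$. At most $100$ further steps of this length take us below $R/8$. Hence $L(R/8)\le\Lambda^{100}L(R/2)$.
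\end{proof}

\subsection{Proofs of Theorems \ref{t:finite} and \ref{t:ucp}}
\begin{proof}[Proof of Theorem \ref{t:finite}]
We continue the argument by contradiction. Let $\tau(r)=\log(1/E(0,r))$. By Proposition \ref{p:doubling} and Lemma \ref{l:thick},
\begin{equation}\label{e:taud}
\tau(R/4)\le C\tau(4R)\qquad\text{for all small }R.
\end{equation}
For $r\le R$ we have $E(0,r)\le C(R/r)^{d+2}E(0,4R)$ by Lemma \ref{l:scale}(ii), and also $E(0,r)\le r^{d+6}$. The geometric mean of the two bounds gives $E(0,r)\le\eta r/R$, with $\eta=e^{-\tau(4R)/2}$. Fix $\vartheta<1/4$. For small $R$ we can apply Theorem \ref{t:three} with the largest even $n\le\alpha\tau(4R)/(3\vartheta)$. The inner term vanishes as $\rho\to0$, so $E(0,R/4)\le Ke^{\vartheta n}4^{-n}\le e^{-n}$. Thus $\tau(R/4)\ge\alpha\tau(4R)/(4\vartheta)$. For small $\vartheta$ this contradicts \eqref{e:taud}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ucp}]
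We may assume that $X_0=0$, $u(0)=0$, and $e_d$ is normal to $\mathcal S$ at $0$. Fix $A\ge2$. For small $r$, the phase in $B_r$ is constant on each side of the $r^A$-neighborhood of $\mathcal S$. These two faces $F_\pm$ do not depend on $r$ or $A$.

Let $r_j\to0$, $X_j\in\mathcal S\cap B_{2r_j}$ and $r_j^{A-1}\le s_j\le r_j$. By \eqref{e:growth}, the maps $u_{X_j,s_j}$ subconverge in $C^1_{loc}$. The limit has zero Cauchy data on $\{t=0\}$, and its Laplacian is $\pi_\pm f(0)$ in the two half-spaces. So it equals $\frac12\pi_\pm f(0)t^2$. By \eqref{e:H} and Remark \ref{r:nonzero} (with $X_j=0$), up to exchanging the signs it is a planar cone with faces $F_\pm$.

Therefore the small balls $B_r$ are flat. By the $C^1$ convergence, $Z\cap B_r$ lies within distance $r^{A-1}$ of $\mathcal S$. Hence $\ell(B_r)=O(r^{A-1})$ for every $A$, and we conclude by Lemma \ref{l:thick}(ii) and Theorem \ref{t:finite}.
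\end{proof}

\section{Blow-up and proof of Theorem \ref{t:main}}
\subsection{The linearized problem}
A \emph{thin minimizer} is a map $V:B_1^+\to\R^{2N}$ that locally minimizes the Dirichlet energy, up to $B_1'$, under the constraint that its trace on $B_1'$ lies in the cone $\{(g,g):g\in F_0\}$.

The variations $(1+s\varphi)V$ and the radial inner variations preserve the constraint. So, if $V\not\equiv0$, Almgren's frequency
\[
r\int_{B_r^+(Y)}|\nabla V|^2\Big/\int_{\partial B_r(Y)\cap\{t>0\}}|V|^2
\]
is nondecreasing in $r$ at every $Y\in B_1'$, and it is constant only if $V$ is homogeneous. Since the constraint is convex, bounded sequences of thin minimizers are strongly precompact in $H^1_{loc}$. A homogeneous thin minimizer that depends only on $t$ has degree $0$ or $1$. Federer's dimension reduction \cite[Appendix A]{Sim} then gives
\begin{equation}\label{e:Fed}
\dim_{\mathcal H}\{Y\in B_1':\text{ the frequency of $V$ at $Y$ exceeds }1\}\le d-2 .
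\end{equation}

\begin{lemma}[Frequency gap]\label{l:gap}
There is $\kappa\in(1,2)$ such that no nonzero homogeneous thin minimizer has degree in $(1,\kappa]$.
\end{lemma}
\begin{proof}
There are finitely many faces, so we may fix $F_0$. Suppose that the degrees of normalized homogeneous thin minimizers $V_j$ decrease to $1$. A component with zero trace is an odd harmonic polynomial, and so it vanishes. Hence $V_j=(w_j,w_j)$, with $w_j\in T_0$, and $w_j\to w\not\equiv0$ with $w$ of degree $1$. Green's identity for $w$ and $t$ on the half-sphere shows that the trace of $w$ has zero mean. Since $F_0$ is pointed, the trace vanishes. Thus $w=-\sigma_0t$, where $\sigma_0\ne0$ and, by minimality, $\sigma_0\cdot g\ge0$ on $F_0$.

Let $G=F_0\cap\sigma_0^\perp$, so that $\sigma_0\cdot g\ge c\dist(g,G)$ on $F_0$. The map $\tilde w=w_j-w$ minimizes $\int|\nabla\tilde w|^2+2\int_{B_1'}\sigma_0\cdot\tilde w$ among maps with trace in $F_0$. It is uniformly small, because the even extension of $|w_j-w|$ is subharmonic. Let $\phi=\dist(\tilde w,G)$. We vary $\tilde w$ towards its projection on $G$, and use the convexity of the distance. This gives
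\[
\int_{B_1^+}\nabla\phi\cdot\nabla\varphi+c\int_{B_1'}\varphi\le0
\]
for test functions $\varphi\ge0$ that vanish where $\phi$ is small. For $x_0\in B_{1/2}'$, consider the harmonic function
\[
b=\eps\big(|x-x_0|^2-(d-1)t^2\big)+ct/2+\eps',
\]
with $\eps$ small and fixed, and $\eps'>0$. For large $j$ we have $b>\phi$ on the spherical boundary of $B_{1/4}^+(x_0)$. Testing with $\varphi=(\phi-b)_+$ gives $\phi\le b$. As $x_0$ and $\eps'$ are arbitrary, $\phi=0$ on $B_{1/2}'$. Then $\sigma_0\cdot w_j$ has zero trace, so it vanishes. This contradicts $\sigma_0\cdot w\not\equiv0$.
\end{proof}

\begin{lemma}[Compactness]\label{l:compact}
Let $u_j$ be the rescalings of $u$ in $o(1)$-flat balls with fixed faces, rotated to have normal $e_d$. Let $D_j$ be the corresponding distances, and assume $\delta_j=D_j(0,1)>0$. Along a subsequence, there is a thin minimizer $V$, with $\int_{B_1^+}|V|\le C$, such that
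\[
c\fint_{B_s^+(Y)}|V|\le\liminf_j\frac{D_j(Y_j,s)}{\delta_j}\le\limsup_j\frac{D_j(Y_j,s)}{\delta_j}\le C\fint_{B_s^+(Y)}|V|
\]
whenever $Y_j\to Y\in B_{1/4}'$ and $s\le1/2$.
\end{lemma}
\begin{proof}
Let $U_j$ be optimal models, with interfaces $\gamma_j$, and let $\frac12c^\pm t^2$ be the limit cone. By Lemma \ref{l:layer}, $(u_j-U_j)/\delta_j\rightharpoonup v$ in $H^1_{loc}(B_1)$. The map $v$ is harmonic for $t\ne0$, and its trace lies in $F_0$. For $g\in F_0$ we have $\Delta(g\cdot v)\le0$, because $g\cdot\mu\ge0=g\cdot\mu_{U_j}$. Set $\hat V(x,t)=(v(x,t),v(x,-t))$. It follows that $\int\nabla\hat V\cdot\nabla\phi\ge0$ for every $\phi$ that satisfies the constraint and has compact support in $B_1$. On the other hand, \eqref{e:sub} and lower semicontinuity give $\int\nabla\hat V\cdot\nabla(\varphi\hat V)\le0$ for all cutoffs $\varphi\ge0$. Hence $\hat V$ is a thin minimizer.

Since $\pi_0c^+=\pi_0c^-$, the vector $e_0=(c^+,-c^-)$ is orthogonal to the constraint. We write $\hat V=V+\psi e_0$ with $V\perp e_0$. Then $V$ is a thin minimizer, and $\psi$ extends to an odd harmonic function in $B_1$.

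Let $\tilde U_j$ be the model in $B_{9/10}$ with interface $\gamma_j-\delta_j\partial_t\psi(\cdot,0)$. The Cauchy data of $(\tilde U_j^\pm-U_j^\pm)/\delta_j$ on the graph of $\gamma_j$ converge to $(0,c^\pm\partial_t\psi)$. By Proposition \ref{p:ext}(ii), these maps converge to $c^\pm\psi$. This gives the upper bound.

Now let $\tilde U_j$ be optimal in $B_s(Y_j)$. By Lemma \ref{l:two}, $(\gamma_j-\tilde\gamma_j)/\delta_j$ subconverges to a function $k$, and $(\tilde U_j^\pm-U_j^\pm)/\delta_j$ subconverges in $B_s(Y)$ to the harmonic map with Cauchy data $(0,c^\pm k)$. This map is $c^\pm\tilde\psi$ for an odd function $\tilde\psi$. Since $|\hat V-\tilde\psi e_0|\ge|V|$, the lower bound follows.
\end{proof}

\subsection{Decay at branching points}
If $u(X)=0$, consider the Weiss energy \cite{Wei,SY1}
\[
W(X,r)=\int_{B_1}\big(|\nabla u_{X,r}|^2+2f(X)\cdot u_{X,r}\big)-2\int_{\partial B_1}|u_{X,r}|^2 .
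\]
Using \eqref{e:EL}, $\mu\cdot u=0$ and \eqref{e:growth}, we find
\[
\partial_rW(X,r)\ge\frac2r\int_{\partial B_1}|Y\cdot\nabla u_{X,r}-2u_{X,r}|^2-C.
\]
For $0<r_0\le\omega$ we set
\[
\cA=\cA(\omega,r_0)=\{X\in\cB(u):\ u(X)=0,\ |W(X,r)-W(X,0^+)|\le\omega\text{ for all }r\le r_0\}.
\]
For each $\omega$, countably many of these sets cover $\cB(u)\cap\{u=0\}$.

Let $\omega_j\to0$, $X_j\in\cA_j=\cA(\omega_j,r_{0,j})$ and $r_j\le\omega_jr_{0,j}$. By the monotonicity of $W$ and Remark \ref{r:nonzero}, we have the following property.
\begin{itemize}
\item[(W)] The maps $u_{X_j,r_j}$ subconverge to a nonzero $2$-homogeneous solution $q$ with constant force. It is also homogeneous about every limit $Y$ of points of $(\cA_j-X_j)/r_j$, and so $Y\cdot\nabla q=0$.
\end{itemize}
Combining (W) with Lemma \ref{l:scale}(i), we see that for $X\in\cA$ and $r\le\omega r_0$ the ball $B_r(X)$ is as flat as we wish, provided that $\omega$ and $E(X,r)$ are small.

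\begin{lemma}[Superlinear decay]\label{l:decay}
There are $M\geq4$ and $\omega_0>0$ such that, if $\omega\le\omega_0$, $X\in\cA$, $r\le\omega r_0$ and $E(X,r)\le\omega_0$, then $D(X,r/M)\le M^{-\kappa}D(X,r)$.
\end{lemma}
\begin{proof}
We first show that, for $M$ large, every sufficiently flat ball centered in $\cB(u)$ satisfies
\begin{equation}\label{e:persist}
D(X,r/M)\ge M^{-\kappa}D(X,r)\quad\Longrightarrow\quad D(X,r/M^2)\ge M^{-\kappa}D(X,r/M).
\end{equation}
If this fails for a given $M$, Lemma \ref{l:compact} gives a thin minimizer whose averages $h(s)=\fint_{B_s^+}|V|$ satisfy
\[
h(1/2)\le C,\qquad h(M^{-1})\ge cM^{-\kappa},\qquad h(M^{-2})\le CM^{-\kappa}h(M^{-1}),
\]
with constants independent of $M$. The even extension of $|V|$ is subharmonic, so $L^1$ and $L^2$ averages control each other at doubled radii. Therefore the mean of the frequency with respect to $ds/s$ is at most $\kappa+C/\log M$ on $[2/M,1/4]$, and at least $\kappa-C/\log M$ on $[1/(2M^2),2/M]$. By monotonicity, the frequency is within $C/\log M$ of $\kappa$ on $[M^{-3/2},M^{-1/2}]$. Letting $M\to\infty$ and rescaling, we get a homogeneous thin minimizer of degree $\kappa$, against Lemma \ref{l:gap}. We fix $M$ for which \eqref{e:persist} holds.

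Fix $\eps_2>0$ such that, for small $\omega$, the bound $E\le\eps_2$ implies the flatness required in \eqref{e:persist}. Suppose that the lemma fails along a sequence with $\omega_j\to0$ and $E(X_j,r_j)\to0$. By \eqref{e:persist}, along the radii $M^{-k}r_j$ the excess grows at least by the factor $M^{2-\kappa}>1$ at each step, until it first exceeds $\eps_2$, at some radius $\rho_j$. The number of steps tends to infinity by Lemma \ref{l:scale}(ii). So, for each $k$ and large $j$,
\[
E(X_j,M^{k+1}\rho_j)\le\eps_2M^{-k(2-\kappa)}.
\]
By Lemma \ref{l:scale}(i) and (W), the limit of $u_{X_j,\rho_j}$ is a planar cone. Then $E(X_j,\rho_j)\to0$, a contradiction.
\end{proof}

\begin{lemma}[Covering]\label{l:cover}
For every $s>d-2$ and $\Lambda>1$ there are $\lambda,\omega>0$ such that, for $X\in\cA$ and $r\le\omega r_0$, one of the following holds:
\begin{itemize}
\item[(a)] $E(X,r/4)\le\bar E(X,r)/\Lambda$;
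\item[(b)] $\cA\cap B_{r/16}(X)$ is covered by finitely many balls $B_{r_i/16}(X_i)$ centered in this set, with $\lambda r\le r_i\le r/16$ and $\sum_ir_i^s\le r^s/\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that both fail along a sequence with $\lambda_j,\omega_j\to0$. Let $\cA_\infty$ be a Hausdorff limit of the closures of the sets $B_{1/16}\cap(\cA_j-X_j)/r_j$. It suffices to show that $\dim_{\mathcal H}\cA_\infty\le d-2$, since a finite cover of this compact set then gives (b) for large $j$.

If the map $q$ in (W) is not a planar cone, $\cA_\infty$ lies in a subspace of dimension $d-2$. Otherwise, after a rotation, $\cA_\infty\subset\{t=0\}$, and Lemma \ref{l:compact} gives a thin minimizer $V$. Since (a) fails, $V\not\equiv0$. Let $Y\in\cA_\infty$. Lemma \ref{l:decay} applies at the approximating points, at every fixed scale. By Lemma \ref{l:compact}, the average of $|V|$ on $B^+_{M^{-k}/4}(Y)$ is at most $CM^{-k\kappa}$ for every $k$. So the frequency at $Y$ is at least $\kappa>1$, and we conclude by \eqref{e:Fed}.
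\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Let $\cB_A$ be the set of points $X\in\cB(u)\cap\{u=0\}$ such that $E(X,r)\ge r^A$ for arbitrarily small $r$. By Theorem \ref{t:finite}, $\cB(u)\cap\{u=0\}=\bigcup_{A\in\mathbb N}\cB_A$. Fix $A$, $s>d-2$ and $\varsigma\in(0,1)$, and define the weight
\[
\zeta(X,r)=r^{s+(d+2)\varsigma}\,\bar E(X,r)^\varsigma .
\]
To each pair $(X,r)$ as in Lemma \ref{l:cover} we assign children $(X_i,r_i)$. In case (b) we use those given by the lemma. In case (a) we take $r_i=r/16$, and at most $C$ points $X_i\in\cA\cap B_{r/16}(X)$ such that the balls $B_{r_i/16}(X_i)$ cover this set. We apply Lemma \ref{l:scale}(ii), to $B_r(X)$ in case (b) and to $B_{r/4}(X)$ in case (a). In both cases
\[
\sum_i\zeta(X_i,r_i)\le C\Lambda^{-\varsigma}\zeta(X,r)\le\tfrac12\zeta(X,r),
\]
if $\Lambda$ is large. Starting from a finite cover of $\cA$ and iterating, we obtain a tree of pairs with finite total weight.

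Each $X\in\cA$ lies in the balls $B_{r_k/16}(X_k)$ of some infinite branch, along which $r_{k+1}/r_k$ is bounded below. If $X\in\cB_A$, Lemma \ref{l:scale}(ii) gives $\bar E(X_k,r_k)\ge c'r_k^A$ for infinitely many $k$, with $c'>0$ independent of $X$. So every point of $\cA\cap\cB_A$ lies in infinitely many balls of a family with $\sum r^{s+(d+2+A)\varsigma}<\infty$. Hence $\mathcal H^{s+(d+2+A)\varsigma}(\cA\cap\cB_A)=0$.

Countably many sets $\cA$ cover $\cB_A$, so $\dim_{\mathcal H}\cB_A\le s+(d+2+A)\varsigma$. We let $\varsigma\to0$ and $s\to d-2$, and take the union over $A$.\qed

\appendix
\section{Complex dilations: proof of Proposition \ref{p:ext}}
(i) We normalize the sum of the norms on the right-hand side to be $1$, and fix $\max\{\theta,\frac12\}<\theta_0<\theta_1<\theta_2<1$. The function $W(x,t)=w(x,t+\gamma(x))-g(x)$ is bounded in $H^1(B_{\theta_2}^+)$, vanishes on $\{t=0\}$, and solves
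\[
\diverg(A(x)\nabla W)=-\Delta g(x).
\]
Here $A$ is holomorphic and $|A-I|\le K\eps$ in $\cL'_{\theta_2}$. By analytic regularity up to the boundary \cite{MN}, the Taylor series $\sum W_k$ of $W$ at $0$ converges in $\cL_{r_*}$, with $r_*=r_*(d)>0$.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\theta_1]$ and to $0$ near $\theta_2$. Set
\[
\Psi_\tau(X)=e^{\tau\chi(|X|)}X,\qquad\log r_*-1\le\operatorname{Re}\tau\le0,\quad|\operatorname{Im}\tau|\le4 .
\]
For real $\tau$ this is a diffeomorphism of $B_{\theta_2}^+$, and $W\circ\Psi_\tau$ solves the pulled-back Dirichlet problem, with the boundary values of $W$. The bilinear form $\mathfrak a_\tau$ and the right-hand side of this problem extend holomorphically to complex $\tau$, because the horizontal part of $\Psi_\tau(X)$ lies in $\cL'_{\theta_2}$.

We claim that the problem is uniformly well posed. Let $s=\log|X|$, $\tilde s=s+\tau\chi(e^s)$, $q=\partial_s\tilde s$ and $m=(d-2)/2>0$. Then $\operatorname{Re}q\ge1$ and $|q|\le K$. If $A=I$,
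\[
\mathfrak a_\tau(V,\varphi)=\int e^{2m\tilde s}\big(q^{-1}\partial_sV\,\partial_s\varphi+q\,\nabla_\omega V\cdot\nabla_\omega\varphi\big)\,ds\,d\omega .
\]
For $V=e^{-m\tilde s}G\in H^1_0$ we choose $\varphi=e^{-m\tilde s}\bar G$, which is $\bar V$ times a smooth unimodular function. The cross term is $-m\,\partial_s|G|^2$ and integrates to zero. So
\[
\operatorname{Re}\mathfrak a_\tau(V,\varphi)=\operatorname{Re}\int q^{-1}|\partial_sG|^2+q\big(m^2|G|^2+|\nabla_\omega G|^2\big)\ge K^{-1}\|\nabla V\|_{L^2}^2 .
\]
This bound persists for small $\eps$. By the Lax--Milgram theorem, the solution $V_\tau$ is holomorphic in $\tau$ and bounded by $K$ in $H^1$. In $B_{\theta_1}^+$ it solves an equation with the smooth matrix $A(e^\tau x)$, which is close to $I$. Hence $|V_\tau|\le K$ in $B_{\theta_0}^+$.

Fix $X\in B_{\theta_0}^+$. For real $\tau$ we have $V_\tau(X)=W(e^\tau X)$. Therefore $V_\tau(X)=\sum e^{k\tau}W_k(X)$ when $\operatorname{Re}\tau<\log r_*$. By the identity theorem, $V_\tau(X)$ is $2\pi i$-periodic in $\tau$. It thus continues $\zeta\mapsto\sum\zeta^kW_k(X)$ to a holomorphic function in the unit disc, bounded by $K$. So $|W_k|\le K$ in $B_{\theta_0}^+$, hence in $B_{\theta_0}$ by parity, and hence in $\cL_{\theta_0}$. The Taylor series converges in $\cL_{\theta_0}$ and gives the required extension.

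(ii) Uniqueness is classical. We solve a Dirichlet problem with datum $g$, extend its solution by (i), and subtract it. With an arbitrarily small loss of radius, this reduces the claim to $g=0$. Let $W\in H^1_0(B_{\theta_2})$ solve
\[
\diverg(A\nabla W)=A_{dd}\,k\ \mathcal H^{d-1}|_{\{t=0\}} .
\]
Its restrictions $W^\pm$ to the two half-balls are analytic up to $\{t=0\}$ in a fixed neighborhood of $0$. To see this, subtract on one side the local Cauchy--Kovalevskaya solution with data $(0,k)$; the remainder solves the homogeneous equation. The argument of (i), now in the whole ball, extends both $W^+$ and $W^-$ to $\cL_{\theta_0}$. The difference $W^+-W^-$ has Cauchy data $(0,k)$.\qed

\section{Spherical means: proof of Proposition \ref{p:pos}}
After a rotation and a dilation, $y=e_1$ and $|\nabla\gamma|\le K\eps$ in $\cL'_{\theta^{-1/2}}$. Let $k^0$ be the kernel for $\gamma=0$, and $m=(d-2)/2$. The spherical mean of $k^0$ is the hypergeometric function ${}_2F_1(m,\frac12;m+\frac12;\rho^2)$. Therefore
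\[
I_{2j}(k^0)=\frac{(m)_j\,(1/2)_j}{(m+1/2)_j\,j!}\ge\frac cj .
\]
It remains to prove that $n|I_n(k_y-k^0)|\le K\eps^2$. The number $nI_n(k_y-k^0)$ is the $n$-th Taylor coefficient of the spherical mean $\mathcal N(\rho)$ of $z\cdot\nabla(k_y-k^0)$. This mean is even, and real for real $\rho$.

Write $z=\rho(\cos s,\omega'\sin s)$, with $s\in[0,\pi]$ and $\omega'\in\mathbb S^{d-3}$. For small $\rho$ we may deform the path of integration to $\tilde s=s-ih\sin s$, where $h>0$ and $e^{2h}<\theta^{-1/2}$. Along it
\[
(z-y)\cdot(z-y)=(\rho-e^{i\tilde s})(\rho-e^{-i\tilde s}).
\]
Let $\mathcal D=\{\rho:|\rho|\le\exp(\frac h2|\sin\arg\rho|)\}\setminus\{\pm1\}$. For $\rho\in\mathcal D$ the point $z$ lies in $\cL'_{\theta^{-1/2}}$. The curve $e^{i\tilde s}=e^{is+h\sin s}$ lies outside $\mathcal D$, and the curve $e^{-i\tilde s}$ lies in the lower half-plane. Both approach the upper half of $\mathcal D$ only at $\pm1$, and at a positive angle. So, for $\rho$ in the part of $\mathcal D$ in the closed first quadrant,
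\[
|(z-y)\cdot(z-y)|\ge K^{-1}(|\rho-1|+s)^2\ge K^{-2}|z-y|^2 .
\]
Moreover, $|\gamma(z)-\gamma(y)|\le K\eps|z-y|$, by the convexity of the Lie ball. Thus $k_y=k^0(1+\psi)^{-m}$, with $|\psi|+|z-y||\nabla\psi|\le K\eps^2$. The second quadrant is symmetric. The deformed integral therefore continues $\mathcal N$ to the upper half of $\mathcal D$, and by reflection to all of $\mathcal D$. For $\operatorname{Re}\rho\ge0$ we get
\[
|\mathcal N(\rho)|\le K\eps^2\int_0^\pi\frac{s^{d-3}\,ds}{(|\rho-1|+s)^{d-1}}\le\frac{K\eps^2}{|\rho-1|}.
\]
We apply Cauchy's formula on the boundary of $\mathcal D$ with the discs of radius $1/n$ around $\pm1$ removed. On the two small arcs $|\rho|^{-n-1}\le8$, so they contribute at most $K\eps^2$. The rest of the contour contributes at most $K\eps^2\int_{c/n}^{\pi/2}e^{-nh\phi/4}\,d\phi/\phi\le K\eps^2$.\qed

\end{document}
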